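\documentclass[12pt,oneside]{article}
\usepackage{amsmath,amssymb}
\title{An Oppenheim-type theorem for systems of diagonal quadratic forms beyond the square-root barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{con}[thm]{Conjecture}
\newenvironment{proof}[1][Proof]{\begin{trivlist}
  \item[\hskip \labelsep {\bfseries #1}]}{\hfill$\square$\end{trivlist}}
\newenvironment{remark}[1][Remark]{\begin{trivlist}
  \item[\hskip \labelsep {\bfseries #1}]}{\end{trivlist}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\Ht}{\operatorname{ht}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}
\maketitle

\begin{abstract}
Let $Q_1,\ldots,Q_t$ be a nonsingular system of real diagonal quadratic forms in $d$ variables.
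We prove that there is an absolute constant $c>0$ with the following property.
If $d\ge (4-c)t+1$, then the forms take simultaneously small values at nonzero integer points
unless there is a real or a $p$-adic obstruction, and the number of such points obeys the
expected asymptotic formula. This contains an Oppenheim-type theorem for irrational systems
and the Hasse principle for rational ones. It passes the square-root barrier $d>4t$ of the
circle method by a number of variables proportional to $t$.
We also show that the asymptotic formula can fail for $d=3t-2$.
\end{abstract}

\section{Introduction}

The Oppenheim conjecture, which is a theorem of Margulis \cite{mar}, says that a nondegenerate
indefinite real quadratic form in at least three variables takes arbitrarily small nonzero values at
integer points, unless it is a multiple of a rational form.
Gorodnik \cite{gor} asked for which systems $Q=(Q_1,\ldots,Q_t)$ of real quadratic forms in $d$ variables one has
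\begin{equation}\label{small}
\inf_{\bar x\in\Z^d-\{\bar 0\}}\ \max_{1\le j\le t}|Q_j(\bar x)|=0.
\end{equation}
He showed that the answer can depend on delicate Diophantine properties of the coefficients,
and he conjectured that this does not happen for pairs of forms in many variables under natural hypotheses.
He also pointed out the main difficulty: the common stabilizer of the forms may be finite,
so that the method of Margulis does not apply.
For integral forms, (\ref{small}) means that an intersection of quadrics has a rational point.
Thus the problem includes the Hasse principle for such varieties.

The general results known so far come from Fourier analysis.
M\"uller \cite{mul} proved (\ref{small}) when the system has a nonsingular real zero and every nonzero
form in the real pencil is irrational and has rank greater than $8t$.
Diagonal inequalities were studied by Cook \cite{cook2} and Freeman \cite{fre}, among others.
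For nonsingular integral systems, the Hasse principle and the Hardy--Littlewood formula were obtained by
Birch \cite{bir} for $d\ge 2t^2+3t$, by Rydin Myerson \cite{rm} for $d\ge 9t$, and recently by
Kim and Yeon \cite{ky} for $d\ge 4t+1$.
For diagonal systems the last bound goes back to the work of Cook \cite{cook1} in 1972.

The condition $d>4t$ is called the {\bf square-root barrier}.
The number of solutions of size $T$ should be of order $T^{d-2t}$. It is the integral of an
exponential sum whose typical size is $T^{d/2}$. When $d<4t$, the integrand is typically
larger than the integral, so no estimate for its absolute value can succeed.
The barrier has been reached or passed for one form \cite{mar,emm,hb1}, for the Hasse principle for pairs in eight variables
\cite{hb2}, for almost all real systems \cite{bgh}, and for systems of special shape, such as the singular
systems built from binary forms in \cite{mat}. See \cite{bw1,woo,bmw} for special problems of higher degree.
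We know of no earlier result that passes it, by more than a bounded number of variables, for all
nonsingular diagonal systems.

In this paper we pass the barrier by a positive proportion of the variables. Let
$$
Q_j(\bar x)=\sum_{i=1}^d\lambda_{ji}x_i^2,\quad j=1,\ldots,t,\qquad
\bar\lambda_i=(\lambda_{1i},\ldots,\lambda_{ti})\in\R^t.
$$
The system is called {\bf nonsingular} if any $t$ of the vectors $\bar\lambda_i$ are linearly independent.
Equivalently, the gradients of the forms are linearly independent at every nonzero complex common zero.
Neither this property nor (\ref{small}) depends on the choice of a basis in the real pencil.
We always choose the basis so that, for some $0\le s\le t$, the forms $Q_1,\ldots,Q_s$ have integer
coefficients and every form with rational coefficients in the pencil is a rational linear combination of them.
We write $Q'=(Q_1,\ldots,Q_s)$ and $Q''=(Q_{s+1},\ldots,Q_t)$.

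\begin{thm}\label{th_lg}
There is an absolute constant $c>0$ with the following property.
Let $Q$ be a nonsingular system of $t$ real diagonal quadratic forms in
\begin{equation}\label{range}
d\ge (4-c)t+1
\end{equation}
variables. Then (\ref{small}) holds iff both of the following conditions are satisfied:
\begin{enumerate}
\item[(a)] $Q$ has a zero in $\R^d-\{\bar 0\}$;
\item[(b)] for every prime $p$, the system $Q'$ has a zero in $\Q_p^d$ at which the gradients of
$Q_1,\ldots,Q_s$ are linearly independent.
\end{enumerate}
\end{thm}

Condition (b) is empty when $s=0$. It cannot be omitted in general: an example with $d=4t$ is given in \cite{ky}.
The two extreme values of $s$ give the following statements.

\begin{cor}\label{cor}
Let $Q$ be as in Theorem \ref{th_lg}.
\begin{enumerate}
\item[(i)] If $Q$ has a nonzero real zero and no nonzero form in its real pencil has rational
coefficients, then $Q(\Z^d)$ is dense in $\R^t$.
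\item[(ii)] If $Q$ has integer coefficients and has a nonzero zero over $\R$ and over every $\Q_p$,
then it has a nonzero integer zero.
\end{enumerate}
\end{cor}

We deduce these results from an asymptotic formula. For a bounded set $\Omega\subset\R^d$ and a
bounded box $I\subset\R^{t-s}$, put
$$
N(T)=\#\{\bar x\in\Z^d\cap T\Omega:\ Q'(\bar x)=\bar 0,\ Q''(\bar x)\in I\}.
$$
The local densities are the measure $\mu$ on the cone $\{Q=\bar 0\}$ and the numbers $\mathfrak S_p$ defined by
\begin{align*}
\mu(\phi)&=\lim_{\rho\to 0^+}(2\rho)^{-t}\int_{\max_j|Q_j(\bar x)|<\rho}\phi(\bar x)\,d\bar x,\qquad \phi\in C_c(\R^d),\\
\mathfrak S_p&=\lim_{k\to\infty}p^{-k(d-s)}\#\{\bar x\in(\Z/p^k\Z)^d:\ Q'(\bar x)=\bar 0\}.
\end{align*}

\begin{thm}\label{th_as}
Let $Q$ be as in Theorem \ref{th_lg}. Then these limits exist, and the product
$\mathfrak S=\prod_p\mathfrak S_p$ converges absolutely. If $\Omega$ is a bounded Borel set with
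$\mu(\partial\Omega)=0$, for example a ball or a cube centered at the origin, then
$$
N(T)=\big(\mathfrak S\,\vol(I)\,\mu(\Omega)+o(1)\big)\,T^{d-2t}\quad\hbox{as }T\to\infty.
$$
Condition (a) implies that the unit ball has positive $\mu$-measure, and condition (b) implies that $\mathfrak S>0$.
\end{thm}

Here $\vol(I)=1$ if $s=t$. The next result shows that Theorem \ref{th_as} is false for every $c>1$.
So the number of variables per form that this formula requires in large systems is at least $3$ and strictly less than $4$.

\begin{thm}\label{th_low}
Let $2t<d\le 3t-2$. There is a nonsingular diagonal system with $s=t$, and another with $s=0$, such that
$T^{2t-d}N(T)\to\infty$ when $\Omega$ is the unit ball and $\bar 0\in I$.
\end{thm}

\begin{remark}
Our constant $c$ is determined by the rate of mixing on one fixed homogeneous space.
It is small, and we have not computed it. Hence (\ref{range}) allows $d\le 4t$ only when $t$ is large.
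The range $d>4t$ is accessible to classical methods and is included for completeness.
The proof uses the diagonal shape of the forms in an essential way.
\end{remark}

The exponential sum of a diagonal system is a product of $d$ theta functions, each of which is a function
on a long closed horocycle. We show that, away from the cusps, a theta function has a power saving
in a local Gowers norm of order five. Five applications of the Cauchy--Schwarz inequality then bound the integral
by the product of these norms over $\lfloor t/4\rfloor$ of the factors at once.
The number of applications does not depend on $t$, so the exponent of the total saving is proportional to $t$.

The Cauchy--Schwarz argument is a form of the generalized von Neumann inequality of Gowers \cite{gow} and
Green and Tao \cite{gt}. Nguyen \cite{ngu} applied higher-order Fourier analysis to linear forms in general position
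in a problem on secret sharing. Br\"udern and Wooley \cite{bw2} used repeated applications of the
Cauchy--Schwarz inequality to reach the square-root barrier for systems of diagonal cubic forms.
Theta functions on homogeneous spaces were used to study quadratic forms in \cite{mark,got,ky}.
Our treatment of the major arcs follows an idea of Bentkus and G\"otze \cite{bg} and Freeman \cite{fre}.

All proofs are given in Section 2. Section 3 lists some questions that remain open.

\section{Proofs}

Theorem \ref{th_lg} and Corollary \ref{cor} follow from Theorem \ref{th_as}, which in turn follows from
a smoothed version, Lemma \ref{l_main}. To prove that lemma, we split each theta function into a bounded part
and a part that comes from the cusps. Lemmas \ref{l_hor}--\ref{l_theta} give cancellation when nearly all
the factors are of the first kind. Lemmas \ref{l_meas} and \ref{l_tail} estimate the other terms in absolute value.

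We write $e(z)=e^{2\pi\ii z}$ and $\Delta_hf(x)=f(x+h)\overline{f(x)}$. For $\im z>0$, put
$$
\vartheta(z)=\sum_{x\in\Z}e(x^2z),\qquad \Ht(z)=\max_{g\in{\rm SL}(2,\Z)}\im (gz).
$$
Let $G$ be the connected double cover of ${\rm SL}(2,\R)$. Its elements are pairs $(g,\sigma)$, where
$\sigma$ is a holomorphic square root of $g_{21}z+g_{22}$ on the upper half-plane, and
$(g,\sigma)(g',\sigma')=(gg',(\sigma\circ g')\sigma')$. We use the one-parameter subgroups
$$
u(\alpha)=\left(\begin{pmatrix}1&\alpha\\0&1\end{pmatrix},1\right),\qquad
a(v)=\left(\begin{pmatrix}v^{1/2}&0\\0&v^{-1/2}\end{pmatrix},v^{-1/4}\right),
$$
which satisfy $u(\alpha)a(v)u(\tau)=u(\alpha+v\tau)a(v)$.

The function $\vartheta$ is a modular form of weight $1/2$ (see \cite{shi}).
For each $g\in\Gamma_1(4)$ there is a unique $(g,\sigma)\in G$ with $\vartheta(gz)=\sigma(z)\vartheta(z)$.
These elements form a lattice $\Gamma$ in $G$, which contains $u(1)$.
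Since $\vartheta$ is holomorphic at the cusps,
\begin{equation}\label{theta_bd}
(\im z)^{1/4}|\vartheta(z)|\ll \Ht(z)^{1/4}.
\end{equation}
Let $\nu$ be the invariant probability measure on $X=\Gamma\backslash G$.
Fix a basis of the Lie algebra of $G$, acting on functions on $X$ by differentiation on the right.
Denote by $\|\phi\|_{C^r}$ the largest supremum of a derivative of $\phi$ of order at most $r$ in this basis.

The representation of $G$ on $L^2_0(X)$ is isolated from the trivial one. On functions invariant
under the central element $\zeta=({\rm id},-1)$ this is the spectral gap for $\Gamma_1(4)$,
and on their orthogonal complement $\zeta$ acts as $-1$. Therefore, by the theorem on decay of matrix coefficients
(see \cite[Section 2.4]{km} or \cite[Section 1.1]{beg}), there are absolute constants $r\ge1$ and $\delta>0$ such that
\begin{equation}\label{mix}
\left|\int_X\phi(xg)\psi(x)\,d\nu(x)-\nu(\phi)\nu(\psi)\right|\ll\|g\|^{-\delta}\|\phi\|_{C^r}\|\psi\|_{C^r}
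\end{equation}
for all $\phi,\psi\in C_c^\infty(X)$ and $g\in G$. Here $\|g\|$ is the norm of the underlying matrix.

The first lemma is well known. We recall its proof by the thickening argument of Margulis.

\begin{lem}\label{l_hor}
Put $\delta'=\delta/(2r+6)$. For $\psi\in C_c^\infty(X)$ and $0<v\le1$,
$$
\left|\int_0^1\psi(u(\alpha)a(v))\,d\alpha-\nu(\psi)\right|\ll v^{\delta'}\|\psi\|_{C^r}.
$$
\end{lem}

\begin{proof}
We may assume that $\varepsilon=v^{\delta'}$ is small.
Let $B$ be the identity component of the preimage in $G$ of the lower triangular group.
The map $(\alpha,b)\mapsto\Gamma u(\alpha)b$ gives coordinates near the closed horocycle,
with $\alpha\in\R/\Z$ and $b\in B$ close to the identity. In these coordinates $d\nu=d\alpha\,db$, where $db$ is a right Haar measure.
Take a smooth $\rho\ge0$ on $X$ that depends only on $b$, is supported where $b$ is within $\varepsilon$
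of the identity, and satisfies $\nu(\rho)=1$ and $\|\rho\|_{C^r}\ll\varepsilon^{-r-2}$.
On its support, $a(v)^{-1}b\,a(v)$ is within $O(\varepsilon)$ of the identity. Hence
$$
\int_X\psi(xa(v))\rho(x)\,d\nu(x)=\int_0^1\psi(u(\alpha)a(v))\,d\alpha+O(\varepsilon\|\psi\|_{C^1}).
$$
By (\ref{mix}), the left side equals $\nu(\psi)+O(v^{\delta/2}\varepsilon^{-r-2}\|\psi\|_{C^r})$,
and $v^{\delta/2}=\varepsilon^{r+3}$.
\end{proof}

Next we show that a function of mean zero is uniform of order five along closed horocycles.
This is a simple case of quantitative multiple mixing (compare \cite{beg}).

\begin{lem}\label{l_unif}
There is an absolute constant $\kappa\in(0,1/2)$ such that for every $v\in(0,1)$ there exist
$b_1,\ldots,b_5\in(0,1)$ with the following property.
Let $h_1,\ldots,h_5$ be independent random variables, where $h_j$ is the difference of two independent
variables uniformly distributed in $[0,b_j]$. Let $L$ be a positive integer, and let $\phi\in C_c^\infty(X)$ satisfy
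$\nu(\phi)=0$ and $\|\phi\|_{C^r}\le1$. Then the function
$f(\alpha)=1_{[-L,L]}(\alpha)\,\phi(u(\alpha)a(v))$ satisfies
$$
\E\left|\int_\R\Delta_{h_1}\cdots\Delta_{h_5}f(\alpha)\,d\alpha\right|\ll Lv^{\kappa},
$$
with an absolute implied constant.
\end{lem}

\begin{proof}
Choose $A\ge2$ with $A\delta/2\ge4r+1$, and then $\kappa>0$ with
$\kappa(2rA^5+1)\le\min(\delta',1/2)$. Put
$$
H=v^{-\kappa},\qquad H_j=H^{A^j}\quad(0\le j\le5),\qquad b_j=vH_j\le v^{1/2}.
$$
Write $h_j=v\tau_j$, so that $|\tau_j|\le H_j$. The probability that $|\tau_j|<H_j^{1/2}$ is at most
$2H_j^{-1/2}\le2H^{-1}$. These events contribute $O(Lv^\kappa)$. So we may fix $\tau_1,\ldots,\tau_5$ with
$H_j^{1/2}\le|\tau_j|\le H_j$.

Define $\psi_0=\phi$ and $\psi_j(x)=\psi_{j-1}(xu(\tau_j))\overline{\psi_{j-1}(x)}$.
Then $\psi_j$ is a product of $2^j$ translates of $\phi$ and $\overline\phi$ by elements $u(\tau)$ with $|\tau|\le5H_j$.
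Since $\|{\rm Ad}\,u(\tau)\|\ll1+\tau^2$, the Leibniz rule gives $\|\psi_j\|_{C^r}\ll H_j^{2r}$. By (\ref{mix}),
$$
|\nu(\psi_j)|\le|\nu(\psi_{j-1})|^2+O\big(H_j^{-\delta/2}H_{j-1}^{4r}\big)\le|\nu(\psi_{j-1})|^2+O(H^{-1}).
$$
As $\nu(\psi_0)=0$, we obtain $\nu(\psi_5)\ll H^{-1}$. Now Lemma \ref{l_hor} gives
$$
\int_0^1\psi_5(u(\alpha)a(v))\,d\alpha\ll H^{-1}+v^{\delta'}H_5^{2r}\ll v^\kappa.
$$
Finally, $\Delta_{h_1}\cdots\Delta_{h_5}f(\alpha)$ is the product of the $1$-periodic function
$\psi_5(u(\alpha)a(v))$ and the indicator function of a set that differs from $[-L,L]$ by a set of measure $O(v^{1/2})$.
The lemma follows.
\end{proof}

We can now name the constant in Theorem \ref{th_lg}. Put
\begin{equation}\label{const}
\eta=\kappa/240,\qquad c=\eta^2/3.
\end{equation}

\begin{lem}\label{l_cs}
Let $f,B_1,\ldots,B_k$ be bounded measurable functions on $\R^t$ such that $|B_j|\le1$ and $f$ vanishes outside a ball $D$.
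Let $U_1,U_1',\ldots,U_k,U_k'$ be independent random vectors of norm at most $C$, where $U_j'$ has the same
distribution as $U_j$. Suppose that $B_j$ is invariant under translation by every value of $U_j$.
Then, with $V_j=U_j-U_j'$,
$$
\left|\int fB_1\cdots B_k\right|^{2^k}\ll_{D,C,k}\E\left|\int\Delta_{V_1}\cdots\Delta_{V_k}f\right|.
$$
\end{lem}

\begin{proof}
The case $k=0$ is trivial. For $k\ge1$, put $f_0=fB_1\cdots B_{k-1}$. By the invariance of $B_k$,
$$
\int f_0B_k=\int B_k(\bar\beta)\,\E f_0(\bar\beta+U_k)\,d\bar\beta.
$$
The last integrand vanishes outside the $C$-neighborhood of $D$. By the Cauchy--Schwarz inequality,
$$
\left|\int f_0B_k\right|^2\ll\int\big|\E f_0(\bar\beta+U_k)\big|^2d\bar\beta
=\E\int\Delta_{V_k}f\prod_{j<k}\Delta_{V_k}B_j.
$$
The function $\Delta_{V_k}f$ vanishes outside $D$, and $\Delta_{V_k}B_j$ has the same invariance as $B_j$.
Raise to the power $2^{k-1}$, and apply Jensen's inequality and the induction hypothesis.
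\end{proof}

From here until the proof of Theorem \ref{th_low}, $Q$ is a fixed nonsingular diagonal system that satisfies (\ref{range}).
Note that $d\ge 3t$ in all cases, and that
\begin{equation}\label{ct}
d\le4t\quad\hbox{implies}\quad ct\ge1,\ \hbox{and in particular } t\ge15.
\end{equation}
Put $\ell_i(\bar\beta)=\bar\lambda_i\cdot\bar\beta$, so that $\bar\beta\cdot Q(\bar x)=\sum_i\ell_i(\bar\beta)x_i^2$.
Any $t$ of the linear forms $\ell_i$ are linearly independent.
We call a function $F$ {\bf admissible} if it is continuous and integrable, and its Fourier transform
$\widehat F(\bar\beta)=\int F(\bar\xi)e(-\bar\beta\cdot\bar\xi)\,d\bar\xi$ has compact support.
Fix an admissible $F$ on $\R^t$ and a vector $\bar y\in(0,\infty)^d$.
The parameter $T$ is large. Implied constants may depend on $Q$, $F$, $\bar y$, and on the set $D$ and the
number $\varepsilon>0$ where these occur.

The following lemma is the source of the cancellation.

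\begin{lem}\label{l_canc}
Suppose that $d\le4t$. Let $\Lambda\subset\{1,\ldots,d\}$ have $m=\lfloor t/4\rfloor$ elements, and let
$f_1,\ldots,f_d$ be measurable functions on $\R$ with $|f_i|\le1$. Suppose that
$f_i(\alpha)=\phi(u(\alpha)a(y_iT^{-2}))$ for $i\in\Lambda$, where $\phi$ is as in Lemma \ref{l_unif}.
Then, uniformly in $\phi$ and the $f_i$,
$$
\int_{\R^t}\widehat F(\bar\beta)\prod_{i=1}^df_i(\ell_i(\bar\beta))\,d\bar\beta\ll T^{-3\eta t}.
$$
\end{lem}

\begin{proof}
Extend $\Lambda$ to a set $\Lambda'$ of $t$ indices. Choose an integer $L$ such that $\widehat F$ is supported in
$D=\{\bar\beta:|\ell_i(\bar\beta)|\le L\hbox{ for }i\in\Lambda'\}$.
Since $F$ is integrable, it is enough to prove the bound with $\widehat F(\bar\beta)$ replaced by
$1_D(\bar\beta)e(-\bar\beta\cdot\bar\xi)$, uniformly in $\bar\xi$.

We have $d-m\le4t-m\le5(t-m)$. Hence the complement of $\Lambda$ is a disjoint union of sets
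$\Lambda_1,\ldots,\Lambda_5$, each with at most $t-m$ elements. Put
$$
f(\bar\beta)=1_D(\bar\beta)e(-\bar\beta\cdot\bar\xi)\prod_{i\in\Lambda}f_i(\ell_i(\bar\beta)),\qquad
B_j(\bar\beta)=\prod_{i\in\Lambda_j}f_i(\ell_i(\bar\beta)).
$$
The forms $\ell_i$, $i\in\Lambda\cup\Lambda_j$, are linearly independent. So there is a linear map
$\iota_j:\R^\Lambda\to\R^t$ such that
$$
\ell_i(\iota_j\bar z)=z_i\quad(i\in\Lambda),\qquad\ell_i(\iota_j\bar z)=0\quad(i\in\Lambda_j).
$$
The function $B_j$ is invariant under translations by the image of $\iota_j$.
Let $U_j=\iota_j\bar z_j$, where the coordinates of $\bar z_j$ are independent, and the $i$-th one is uniformly
distributed in the interval $[0,b_j]$ that Lemma \ref{l_unif} provides for $v=y_iT^{-2}$.
We apply Lemma \ref{l_cs} with $k=5$.

Two differencings turn the character $e(-\bar\beta\cdot\bar\xi)$ into $1$.
In the coordinates $\ell_i$, $i\in\Lambda'$, the rest of $f$ is a product of functions of one variable.
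Therefore, with $h_{ji}=\ell_i(V_j)$,
$$
\left|\int\Delta_{V_1}\cdots\Delta_{V_5}f\right|\ll
(2L)^{t-m}\prod_{i\in\Lambda}\left|\int_\R\Delta_{h_{1i}}\cdots\Delta_{h_{5i}}\big(1_{[-L,L]}f_i\big)\right|.
$$
The variables $h_{ji}$, $1\le j\le5$, $i\in\Lambda$, are independent. By Lemma \ref{l_unif}, the expectation of the
product is $O(T^{-2\kappa m})$. Hence $\int fB_1\cdots B_5\ll T^{-\kappa m/16}$.
By (\ref{ct}) we have $m\ge t/5$, so $\kappa m/16\ge\kappa t/80=3\eta t$.
\end{proof}

We shall apply this to a truncated theta function. The formula $\Theta(g,\sigma)=\sigma(\ii)^{-1}\vartheta(g\ii)$
defines a function on $X$, and
$$
\Theta(u(\alpha)a(v))=v^{1/4}\vartheta(\alpha+\ii v).
$$
Fix a smooth $\chi:\R\to[0,1]$ that equals $1$ on $(-\infty,1]$ and $0$ on $[2,\infty)$. For $K\ge2$, put
$$
\Theta_K(g,\sigma)=K^{-1/4}\,\chi\big(\Ht(g\ii)/K\big)\,\Theta(g,\sigma).
$$

\begin{lem}\label{l_theta}
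We have $\Theta_K\in C_c^\infty(X)$, $\nu(\Theta_K)=0$, and $\|\Theta_K\|_{C^r}\ll1$ uniformly in $K$.
\end{lem}

\begin{proof}
The support is compact because $\Ht(g\ii)\le2K$ on it. Translation by $\zeta$ changes the sign of $\Theta_K$, so
$\nu(\Theta_K)=0$.

Fix $(g,\sigma)$ with $\Ht(g\ii)\le2K$, and let $(g',\sigma')$ vary near the identity. Then
$$
\Theta\big((g,\sigma)(g',\sigma')\big)=\sigma'(\ii)^{-1}f(g'\ii),\qquad\hbox{where } f(z)=\sigma(z)^{-1}\vartheta(gz).
$$
The function $f$ is holomorphic, and $\log\Ht$ is $1$-Lipschitz in the hyperbolic metric.
So (\ref{theta_bd}) gives $f\ll K^{1/4}$ in the hyperbolic disc of radius $1$ about $\ii$. By Cauchy's estimates, the derivatives of
$\Theta$ of order at most $r$ at $(g,\sigma)$ are $O(K^{1/4})$.

If $\Ht(g\ii)<K$, the cutoff is constant near $g$. Otherwise, choose $\gamma\in{\rm SL}(2,\Z)$ with
$\im(\gamma g\ii)=\Ht(g\ii)\ge2$. A point with imaginary part greater than $1$ is highest in its orbit. Hence, by the Iwasawa
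decomposition of $\gamma g$, for $g'$ near the identity we have
$$
\Ht(gg'\ii)=\im(\gamma gg'\ii)=\Ht(g\ii)\,\im(kg'\ii)
$$
with a fixed $k\in{\rm SO}(2)$. Thus the cutoff is smooth, and its derivatives are bounded uniformly in $K$.
\end{proof}

We turn to the contribution of the cusps. Put
$$
\theta_i(\alpha)=\vartheta(\alpha+\ii y_iT^{-2}),\qquad
R(\alpha)=\min_{q\in\mathbb N}\ \max\big(q,\ T^2\,{\rm dist}(q\alpha,\Z)\big).
$$
By Dirichlet's theorem, $1\le R(\alpha)\le T$. The formula $\im(gz)=\im z/|g_{21}z+g_{22}|^2$ and (\ref{theta_bd}) show that
\begin{equation}\label{htR}
\Ht(\alpha+\ii y_iT^{-2})\asymp T^2R(\alpha)^{-2},\qquad\theta_i(\alpha)\ll T\,R(\alpha)^{-1/2}.
\end{equation}
The next lemma bounds the measure of the set where more than $t$ of the numbers $R(\ell_i(\bar\beta))$ are small.
It applies to any ordering of the forms $\ell_i$.

\begin{lem}\label{l_meas}
Let $D\subset\R^t$ be a ball, $t/2\le m\le t$, $n=t+m$, and $1\le R_1,\ldots,R_n\le2T$.
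The set of $\bar\beta\in D$ such that $R(\ell_i(\bar\beta))\le R_i$ for $i=1,\ldots,n$ has measure
$$
\ll T^{-2t}\prod_{i=1}^nR_i^{1+\varepsilon}\max\big(1,R_iT^{-2m/n}\big).
$$
\end{lem}

\begin{proof}
Take a Schwartz function $\Phi\ge0$ on $\R$ such that $\Phi\ge1$ on $[-1,1]$ and $\widehat\Phi$ is supported in $[-1,1]$.
The indicator function of $\{\alpha:R(\alpha)\le R_i\}$ is bounded above by
$$
M_i(\alpha)=\sum_{q\le R_i}\sum_{k\in\Z}\Phi\left(\frac{T^2(q\alpha-k)}{R_i}\right)
=\frac{R_i}{T^2}\sum_{q\le R_i}\sum_{k\in\Z}\widehat\Phi\left(\frac{kR_i}{T^2}\right)e(kq\alpha),
$$
where we used Poisson summation. Thus $M_i$ is a trigonometric polynomial of degree at most $T^2$. Its coefficients satisfy
$$
\widehat M_i(0)\ll R_i^2T^{-2},\qquad\widehat M_i(l)\ll R_iT^{-2}\rho_i(l)\quad(l\ne0),
$$
where $\rho_i(l)$ is the number of positive divisors of $l$ not exceeding $R_i$. Put $p=n/m$, so that $2\le p\le3$. We have
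$$
\sum_{1\le l\le T^2}\rho_i(l)^p\le\sum_{q_1,q_2,q_3\le R_i}\frac{T^2}{{\rm lcm}(q_1,q_2,q_3)}\ll T^2R_i^\varepsilon,
$$
because $O(q^{\varepsilon/3})$ triples have a given least common multiple $q\le R_i^3$. Therefore
\begin{equation}\label{lp}
\|\widehat M_i\|_{\ell^p}\ll R_i^2T^{-2}+R_i^{1+\varepsilon}T^{-2+2/p}
\ll T^{-2t/n}R_i^{1+\varepsilon}\max\big(1,R_iT^{-2m/n}\big).
\end{equation}

Let $\Psi\ge1_D$ be an admissible function on $\R^t$. The measure in question is at most
$$
\int\Psi(\bar\beta)\prod_{i=1}^nM_i(\ell_i(\bar\beta))\,d\bar\beta\ll\sum_{\bar l\in Z}\prod_{i=1}^n|\widehat M_i(l_i)|,
$$
where $Z$ is the set of $\bar l\in\Z^n$ such that $-\sum_il_i\bar\lambda_i$ lies in the support of $\widehat\Psi$.
By nonsingularity, any $m$ coordinates of $\bar l\in Z$ determine the other $t$ up to $O(1)$ choices.
Let $\Lambda_1,\ldots,\Lambda_n$ be the sets of $m$ consecutive indices modulo $n$. Each index lies in exactly $m$ of them.
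By H\"older's inequality, the last sum is at most
$$
\prod_{k=1}^n\Big(\sum_{\bar l\in Z}\prod_{i\in\Lambda_k}|\widehat M_i(l_i)|^p\Big)^{1/n}
\ll\prod_{k=1}^n\prod_{i\in\Lambda_k}\|\widehat M_i\|_{\ell^p}^{p/n}=\prod_{i=1}^n\|\widehat M_i\|_{\ell^p}.
$$
It remains to use (\ref{lp}).
\end{proof}

By (\ref{htR}), there is a constant $C_0$ such that $\Ht(\alpha+\ii y_iT^{-2})\ge T^{2\eta}$ implies $R(\alpha)\le C_0T^{1-\eta}$.
If $d\le4t$, let $\mathcal B$ be the set of $\bar\beta\in\R^t$ such that $R(\ell_i(\bar\beta))\le C_0T^{1-\eta}$
for at least $\eta t$ indices $i$. If $d>4t$, let $\mathcal B=\R^t$. Define the major arcs by
$$
\mathfrak M(P)=\{\bar\beta\in\R^t:\ R(\ell_i(\bar\beta))\le P\ \hbox{ for }i=1,\ldots,d\}.
$$
Note that $\mathfrak M(1/2)$ is empty.

\begin{lem}\label{l_tail}
For every ball $D\subset\R^t$, uniformly in $P\ge1/2$,
$$
\int_{(D\cap\mathcal B)-\mathfrak M(P)}\ \prod_{i=1}^dR(\ell_i(\bar\beta))^{-1/2}\,d\bar\beta\ll T^{-2t}P^{-1/3}.
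$$
\end{lem}

\begin{proof}
Split $D\cap\mathcal B$ into the sets on which $R_i/2<R(\ell_i(\bar\beta))\le R_i$, where the $R_i\in[1,2T]$ are powers of $2$.
Consider a nonempty such set, and reorder the indices so that $R_1\le\cdots\le R_d$.
Denote the integral over this set by $T^{-2t}W$. We claim that
\begin{equation}\label{W}
W\ll R_d^{-1/2+\varepsilon}.
\end{equation}
Outside $\mathfrak M(P)$ we have $R_d>P$, and there are $O((\log2R_d)^d)$ sets with a given largest parameter $R_d$.
So the claim implies the lemma.

If $d>4t$, apply Lemma \ref{l_meas} with $m=t$. Since $R_i\le R_{i+2t}$, it gives
$$
W\ll R_d^\varepsilon\prod_{i\le2t}R_i^{1/2}\prod_{i>2t}R_i^{-1/2}\le R_d^{-1/2+\varepsilon}.
$$

Now let $d\le4t$. Apply Lemma \ref{l_meas} with $m=\lceil t/2\rceil$, so that $2m/n\ge2/3$. Using
$\prod_{i>n}R_i^{-1/2}\le R_n^{-(d-n)/2}(R_n/R_d)^{1/2}$, we get
$W\ll R_d^\varepsilon(R_n/R_d)^{1/2}M$, where
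$$
M=R_n^{\,n-d/2}\max\big(1,R_nT^{-2/3}\big)^n\prod_{i\le n}(R_i/R_n)^{1/2}.
$$
It is enough to show that $M\ll R_n^{-1/2}$. We have $n\le(3t+1)/2$, so (\ref{range}) gives
$n-d/2\le-(1-c)t/2$. This settles the case $R_n\le T^{2/3}$.

Otherwise, $R_n\asymp T^{1-x}$ for some $x\in[0,1/3]$. By the definition of $\mathcal B$, we have
$R_i\ll T^{1-\eta}$ for $i\le\lceil\eta t\rceil$. Hence $M\ll T^{\omega}$, where
\begin{align*}
\omega&=-\frac{(1-x)(1-c)t}{2}+\frac{3t+1}{2}\Big(\frac13-x\Big)-\frac{\eta t}{2}\max(0,\eta-x)\\
&\le\frac{ct}{2}+\frac16-t\Big(x+\frac\eta2\max(0,\eta-x)\Big)\ \le\ \frac{ct}{2}+\frac16-\frac{\eta^2t}{2}.
\end{align*}
By (\ref{const}) and (\ref{ct}), the last expression equals $1/6-ct\le-5/6$. This proves (\ref{W}).
\end{proof}

We are ready to prove a smoothed form of Theorem \ref{th_as}. Put
$$
w_{\bar y}(\bar x)=\exp\Big(-2\pi\sum_iy_ix_i^2\Big),\qquad
E(\bar\gamma)=\int_{\R^d}w_{\bar y}(\bar x)e(\bar\gamma\cdot Q(\bar x))\,d\bar x.
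$$
Then $|E(\bar\gamma)|=\prod_i|2(y_i-\ii\ell_i(\bar\gamma))|^{-1/2}$. By nonsingularity, at least $d-t+1$ of the numbers
$|\ell_i(\bar\gamma)|$ are $\gg\|\bar\gamma\|$. Since $(d-t+1)/2>t$, the function $E$ is integrable.
Let $J(\bar y)=\int_{\R^t}E(\bar\gamma)\,d\bar\gamma$.

Denote by $\mathcal R$ the set of $\bar\beta\in\R^t$ such that all $\ell_i(\bar\beta)$ are rational.
By our choice of basis in the pencil, $\mathcal R=\Q^s\times\{\bar0\}$.
For $\bar\beta\in\mathcal R$, let $q_i=q_i(\bar\beta)$ be the denominator of $\ell_i(\bar\beta)$, and put
$$
S(\bar\beta)=\prod_{i=1}^d\frac1{q_i}\sum_{x\bmod q_i}e(\ell_i(\bar\beta)x^2).
$$
The standard bound for Gauss sums gives $S(\bar\beta)\ll\prod_iq_i^{-1/2}$.

\begin{lem}\label{l_main}
The series $\sum|S(\bar\beta)|$ over any bounded subset of $\mathcal R$ converges, and
$$
\lim_{T\to\infty}T^{2t-d}\sum_{\bar x\in\Z^d}w_{\bar y}(\bar x/T)F(Q(\bar x))
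=J(\bar y)\sum_{\bar\beta\in\mathcal R}\widehat F(\bar\beta)S(\bar\beta).
$$
\end{lem}

\begin{proof}
By Fourier inversion, the sum over $\bar x$ equals
$$
\mathcal N=\int_{\R^t}\widehat F(\bar\beta)\Pi(\bar\beta)\,d\bar\beta,\qquad\hbox{where }
\Pi(\bar\beta)=\prod_{i=1}^d\theta_i(\ell_i(\bar\beta)).
$$
We first show that, for fixed $P\ge1$,
\begin{equation}\label{minor}
\limsup_{T\to\infty}\ T^{2t-d}\left|\mathcal N-\int_{\mathfrak M(P)}\widehat F\,\Pi\right|\ll P^{-1/3}.
\end{equation}
For $d>4t$, this follows at once from (\ref{htR}) and Lemma \ref{l_tail}.
Suppose that $d\le4t$. With $K=T^{2\eta}$, write $\theta_i=\theta_i^\flat+\theta_i^\sharp$, where
\begin{align*}
\theta_i^\flat(\alpha)&=\chi\big(\Ht(\alpha+\ii y_iT^{-2})/K\big)\,\theta_i(\alpha)\\
&=y_i^{-1/4}\,T^{(1+\eta)/2}\,\Theta_K\big(u(\alpha)a(y_iT^{-2})\big).
\end{align*}
Then $\Pi=\sum_{\mathcal A}\Pi_{\mathcal A}$, where $\mathcal A$ runs over the subsets of $\{1,\ldots,d\}$ and
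$$
\Pi_{\mathcal A}(\bar\beta)=\prod_{i\in\mathcal A}\theta_i^\sharp(\ell_i(\bar\beta))\prod_{i\notin\mathcal A}\theta_i^\flat(\ell_i(\bar\beta)).
$$

If $|\mathcal A|<\eta t$, choose a set $\Lambda$ of $\lfloor t/4\rfloor$ indices outside $\mathcal A$.
Using $\theta_i^\sharp\ll T$ and Lemmas \ref{l_canc} and \ref{l_theta}, we get
$$
\int\widehat F\,\Pi_{\mathcal A}\ll T^{|\mathcal A|}\,T^{(1+\eta)(d-|\mathcal A|)/2}\,T^{-3\eta t}\le T^{d/2-\eta t/2}.
$$
This is $o(T^{d-2t})$, because $4t-d<ct<\eta t$.

Let $\Pi^*$ be the sum of the $\Pi_{\mathcal A}$ with $|\mathcal A|\ge\eta t$. It vanishes outside $\mathcal B$,
and by (\ref{htR}) it is $O\big(T^d\prod_iR(\ell_i(\bar\beta))^{-1/2}\big)$. For large $T$, all the factors $\theta_i^\flat$
vanish on $\mathfrak M(P)$, so $\Pi^*=\Pi$ there. Now (\ref{minor}) follows from Lemma \ref{l_tail}.

Next we describe the major arcs. Fix $\bar\beta_0\in\mathcal R$, and let $\bar\gamma$ vary in a bounded set.
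For large $T$, the minimum defining $R(\ell_i(\bar\beta_0+T^{-2}\bar\gamma))$ is attained at $q=q_i(\bar\beta_0)$, so
\begin{equation}\label{Rloc}
R\big(\ell_i(\bar\beta_0+T^{-2}\bar\gamma)\big)=q_i(\bar\beta_0)\max(1,|\ell_i(\bar\gamma)|).
\end{equation}
Splitting the sum $\theta_i$ into residue classes modulo $q_i(\bar\beta_0)$ produces Riemann sums. Hence, uniformly in $\bar\gamma$,
\begin{equation}\label{riem}
T^{-d}\,\Pi(\bar\beta_0+T^{-2}\bar\gamma)\to S(\bar\beta_0)E(\bar\gamma).
\end{equation}

Consider finitely many points $\bar\beta_0\in\mathcal R$ in an open ball $D$. For large $T$, the sets
$\bar\beta_0+T^{-2}\{\bar\gamma:\max_i|\ell_i(\bar\gamma)|\le1\}$ are disjoint and lie in $D\cap\mathcal B$.
By (\ref{Rloc}) and Lemma \ref{l_tail} with $P=1/2$, the sum of $\prod_iq_i(\bar\beta_0)^{-1/2}$ over these points is bounded
independently of their choice. This proves the first assertion of the lemma.

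Take $D$ to be an open ball containing the support of $\widehat F$. Let $\mathcal R_P$ be the finite set of $\bar\beta_0\in\mathcal R\cap D$
with all $q_i(\bar\beta_0)\le P$, and put
$$
V_P(\bar\beta_0)=\{\bar\gamma:\ q_i(\bar\beta_0)|\ell_i(\bar\gamma)|\le P\ \hbox{ for }i=1,\ldots,d\}.
$$
Suppose that $\bar\beta\in\mathfrak M(P)$ lies in the support of $\widehat F$. Each $\ell_i(\bar\beta)$ is within $PT^{-2}$
of a fraction with denominator at most $P$. Let $\bar\beta_0$ be the point at which $\ell_1,\ldots,\ell_t$ are equal to the first $t$
of these fractions. Then $\bar\beta-\bar\beta_0=O(PT^{-2})$, and $\bar\beta_0$ belongs to a finite set independent of $T$.
For $i>t$, the number $\ell_i(\bar\beta_0)$ is within $O(PT^{-2})$ of a fraction with denominator at most $P$,
and so is equal to it when $T$ is large. Thus $\bar\beta_0\in\mathcal R_P$.
By (\ref{Rloc}), on the support of $\widehat F$ the set $\mathfrak M(P)$ coincides with the disjoint union of the sets
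$\bar\beta_0+T^{-2}V_P(\bar\beta_0)$, $\bar\beta_0\in\mathcal R_P$. By (\ref{riem}),
$$
\lim_{T\to\infty}T^{2t-d}\int_{\mathfrak M(P)}\widehat F\,\Pi
=\sum_{\bar\beta_0\in\mathcal R_P}\widehat F(\bar\beta_0)S(\bar\beta_0)\int_{V_P(\bar\beta_0)}E(\bar\gamma)\,d\bar\gamma.
$$
Let $P\to\infty$. The lemma follows from (\ref{minor}) and dominated convergence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th_as}]
We begin with the singular series. Regard $S$ as a function on $\Q^s/\Z^s$. If $q\bar\beta\in\Z^s$, then
$$
S(\bar\beta)=q^{-d}\sum_{\bar x\bmod q}e(\bar\beta\cdot Q'(\bar x)).
$$
By the Chinese remainder theorem, $S(\bar\beta_1+\bar\beta_2)=S(\bar\beta_1)S(\bar\beta_2)$ when $\bar\beta_1$ and $\bar\beta_2$ have coprime orders.
The sum of $S$ over $p^{-k}\Z^s/\Z^s$ is the $k$-th term of the sequence that defines $\mathfrak S_p$.
By Lemma \ref{l_main}, the series $\sum_{\Q^s/\Z^s}S(\bar\beta)$ converges absolutely.
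Hence the limits $\mathfrak S_p$ exist, and the product $\prod_p\mathfrak S_p$ converges absolutely to the sum of this series.
Under condition (b), Hensel's lemma gives $\mathfrak S_p>0$ for every $p$, and therefore $\mathfrak S>0$.

Apply Lemma \ref{l_main} to
$$
F(\bar\xi)=F_0(\xi_{s+1},\ldots,\xi_t)\prod_{j=1}^s\left(\frac{\sin\pi\xi_j}{\pi\xi_j}\right)^2,
$$
where $F_0$ is admissible on $\R^{t-s}$. On $\Z^s$, the product is the indicator function of $\bar0$.
The integer translates of its Fourier transform sum to $1$. Thus
\begin{equation}\label{F0}
T^{2t-d}\sum_{\bar x\in\Z^d:\ Q'(\bar x)=\bar0}w_{\bar y}(\bar x/T)F_0(Q''(\bar x))\to\mathfrak S\,J(\bar y)\int F_0.
\end{equation}
For each $\varepsilon>0$ there are admissible $F_\pm$ with $F_-\le1_I\le F_+$ and $\int(F_+-F_-)<\varepsilon$.
To construct them, approximate $1_I$ from below and above by smooth compactly supported functions, and convolve these with an
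admissible Schwartz approximate identity. Then subtract or add a small multiple of the admissible function
$$
\prod_j\left(\frac{\sin^2\pi\xi_j}{\xi_j^2}+\frac{\cos^2\pi\xi_j}{(\xi_j+1/2)^2}\right)\asymp\prod_j\frac1{1+\xi_j^2}.
$$
It follows that (\ref{F0}) also holds for $F_0=1_I$.

Let $\omega_T$ be the measure that gives mass $T^{2t-d}$ to $\bar x/T$ for each $\bar x\in\Z^d$ with $Q'(\bar x)=\bar0$ and $Q''(\bar x)\in I$.
Let $\mu_\rho$ be $(2\rho)^{-t}$ times Lebesgue measure on $\{\max_j|Q_j|<\rho\}$.
The image of the measure $w_{\bar y}(\bar x)\,d\bar x$ under $Q$ has the integrable characteristic function $E$.
So it has a continuous density, whose value at $\bar0$ is $J(\bar y)$. Hence, for every $\bar y\in(0,\infty)^d$,
\begin{equation}\label{lapl}
\lim_{\rho\to0^+}\mu_\rho(w_{\bar y})=J(\bar y),\qquad
\lim_{T\to\infty}\omega_T(w_{\bar y})=\mathfrak S\vol(I)J(\bar y).
\end{equation}
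Let $\phi\in C_c(\R^d)$. Both families of measures are invariant under sign changes of the coordinates, so we may assume that $\phi$
is even in each variable. Put $w=w_{(1,\ldots,1)}$. The Stone--Weierstrass theorem, applied to $\phi/w$ as a function of
$(x_1^2,\ldots,x_d^2)$, gives a linear combination $\phi_\varepsilon$ of the functions $w_{\bar y}$ with
$|\phi-\phi_\varepsilon|\le\varepsilon w$. By (\ref{lapl}) and positivity of the measures, the limit $\mu(\phi)$ exists, and
$\omega_T(\phi)\to\mathfrak S\vol(I)\mu(\phi)$.
Therefore $\omega_T(\Omega)\to\mathfrak S\vol(I)\mu(\Omega)$ for every bounded Borel set $\Omega$ with $\mu(\partial\Omega)=0$.
This is the asymptotic formula.

The measure $\mu$ is locally finite and homogeneous of degree $d-2t$ under dilations. So it gives no mass to the boundary of a ball or a cube
centered at the origin. Near a nonzero real zero, $Q$ is a submersion, and $\mu$ is a smooth positive measure on $\{Q=\bar0\}$ there.
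Thus (a) implies that the unit ball has positive measure.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th_lg} and Corollary \ref{cor}]
Suppose that (a) and (b) hold. Take $\Omega$ to be the unit ball. By Theorem \ref{th_as}, $N(T)\to\infty$ for every box $I$ of positive volume.
With $I=(-\varepsilon,\varepsilon)^{t-s}$ this gives (\ref{small}). When $s=0$, it gives Corollary \ref{cor}(i).

Conversely, suppose that (\ref{small}) holds. Then (a) holds, since otherwise $\max_j|Q_j(\bar x)|\gg\|\bar x\|^2$.
By nonsingularity, the same lower bound holds for all $\bar x$ with at most $t$ nonzero coordinates.
So, for small $\varepsilon\in(0,1)$, a nonzero integer solution of $\max_j|Q_j(\bar x)|<\varepsilon$ has more than $t$ nonzero coordinates.
The Jacobian matrix of $Q$ has columns $2x_i\bar\lambda_i$, so it has rank $t$ at this point.
Moreover $Q'(\bar x)=\bar0$, because $Q'(\bar x)\in\Z^s$. This gives (b).

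If $s=t$, every nonzero $p$-adic zero has more than $t$ nonzero coordinates, so the gradients are independent there.
Hence Corollary \ref{cor}(ii) is a special case of Theorem \ref{th_lg}.
\end{proof}

The last proof uses a classical identity for finite differences.

\begin{proof}[Proof of Theorem \ref{th_low}]
For $\omega=0$ or $\omega=\pi$, put
$$
Q_j(\bar x)=\sum_{i=1}^d(-1)^i\binom{d-1}{i-1}(i-\omega)\,i^{j-1}x_i^2,\quad j=1,\ldots,t.
$$
By the Vandermonde formula, both systems are nonsingular. The first has $s=t$.
A nonzero rational form in the pencil of the second would give a nonzero polynomial of degree at most $t$ that vanishes at $\pi$
and takes rational values at $1,\ldots,d$. Such a polynomial has rational coefficients, which is impossible. So the second system has $s=0$.

For every polynomial $f$ of degree at most $d-2$, we have $\sum_i(-1)^i\binom{d-1}{i-1}f(i)=0$.
Hence all $Q_j$ vanish at $(g(1),\ldots,g(d))$ whenever $g$ is a polynomial of degree at most $(d-t-2)/2$.
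These vectors form a rational subspace of dimension $k=\lfloor(d-t)/2\rfloor$, so $N(T)\gg T^k$.
Since $d\le3t-2$, we have $k\ge(d-t-1)/2>d-2t$.
\end{proof}

\section{Open Problems}

Theorems \ref{th_as} and \ref{th_low} leave a gap between $3t$ and $(4-c)t$.
Our method cannot close it, because each application of the Cauchy--Schwarz inequality halves the exponent of the saving.
A linear subspace on which a nonsingular system vanishes has dimension at most $(d-t+1)/2$.
This is less than $d-2t$ when $d\ge3t+2$, which suggests the following.

\begin{con}
Theorem \ref{th_as} holds for every nonsingular diagonal system with $d\ge3t+2$.
\end{con}

For $t=1$ this is the classical range $d\ge5$. We mention two further problems.

\begin{enumerate}
\item Can the barrier be passed by a positive proportion for systems that are not diagonal?
Lemma \ref{l_canc} depends on the factorization of the exponential sum.
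A natural first case is the family $Q(g\bar x)$, $g\in{\rm GL}(d,\R)$, considered in \cite{gor}, with $Q$ diagonal.
Theorem \ref{th_lg} decides (\ref{small}) when $g$ is the product of a diagonal matrix and a rational matrix.
For general $g$, the exponential sum is a Siegel theta function that does not factor.

\item The examples in Theorem \ref{th_low} have too many solutions, not too few. So they do not limit Corollary \ref{cor}(i),
and one may expect it to hold for all $d>2t$. For $t=1$ this is the diagonal case of the theorem of Margulis.
For $t=2$ it would concern pairs of forms in five variables, which are far beyond the present method.
\end{enumerate}

\end{document}
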